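# A Brill–Noether theorem for arbitrary projective varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any smooth complex projective variety of dimension $r$. We prove that a component of the space of maps from curves of general moduli to $X$ is generically unobstructed as soon as its curves pass through $n_0(r)$ general points. The bound does not depend on $X$, the genus or the degree, and $r+2$ points suffice in large genus. The same holds for logarithmic maps. We deduce Brill–Noether theorems for all toric varieties and, in large genus, for quadrics. We also give a criterion in every genus for the nonvanishing of logarithmic Tevelev degrees of toric varieties.

## 1. Introduction

Tevelev degrees count maps from a general pointed curve through general points of a variety. Lian and Sakran [LS], following Cela and Iribar López [CI], compute logarithmic Tevelev degrees of some toric varieties in genus $0$. In positive genus there is a basic obstacle: for most targets, maps from a general curve are not known to move in families of the expected dimension.

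### Setting

Let $X$ be a smooth complex projective variety of dimension $r\ge1$. Let $\Delta=\sum\Delta_i$ be a simple normal crossings divisor, possibly empty. Fix a curve class $\beta\ne0$ and, for $j=1,\dots,m$, a nonzero vector $(\mu_{ij})_i$ of nonnegative integers.

A *map* is a morphism $f:C\to X$ of class $\beta$ from a smooth projective curve of genus $g$, together with distinct points $q_j$ such that $f^*\Delta_i=\sum_j\mu_{ij}q_j$. Put
$$E_f=f^*T_X(-\log\Delta)+df(T_C)\subset f^*T_X .$$
If $\Delta=\emptyset$, this is $f^*T_X$. For fixed $C$, the space of maps has expected dimension
$$\chi(E_f)=-(K_X+\Delta)\cdot\beta+m+r(1-g).$$
It is smooth of this dimension wherever $H^1(E_f)=0$.

A *dominant component* is an irreducible component of the stack of maps, with $C$ varying, that dominates $M_g$. We call it *unobstructed* if $H^1(E_f)=0$ for its general member.

### Previous results

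- For $X=\mathbb P^r$, nondegenerate maps from a general curve are unobstructed (Griffiths–Harris [GH], Gieseker [Gi]). Farkas [Fa] proved the dimension statement for the blow-up of $\mathbb P^r$ along a linear space.
- Cela and Lian [CL1] treated surfaces. They asked whether there is a Brill–Noether theorem for toric varieties of any dimension [CL1, Question 1.5].
- For arbitrary $X$, Lian and Pandharipande [LP] proved unobstructedness for maps from a general $n$-pointed curve through $n\ge g+1$ general points. They identify the lack of a general Brill–Noether theory as one of the two main difficulties of the subject.
- Existence or interpolation theorems are known for $\mathbb P^r$ [La], its blow-ups along a linear space [CL2, CL3], and quadrics [Q]. The last paper leaves open whether every component of nondegenerate maps to a quadric has the expected dimension.

### New results

**Theorem A.** *For each $r$ there is an integer $g_0(r)$ with the following property. Put $n_0(r)=\max(g_0(r),r+2)$. Suppose that the curves of a dominant component pass through $n$ general points of $X$, where*
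$$n\ge n_0(r),\qquad\text{or}\qquad g\ge g_0(r)\ \text{ and }\ n\ge r+2. \tag{1}$$
*Then the component is unobstructed.*

The number $r+2$ cannot be replaced by $r+1$ in general (§8).

**Corollary.** *Assume (1), and let $(C,p_1,\dots,p_n)$ and $x_1,\dots,x_n\in X$ be general. The scheme of maps with $f(p_i)=x_i$ is empty or generically smooth of pure dimension $\chi(E_f)-rn$. In particular, when this number is $0$, the geometric (logarithmic) Tevelev degree is a finite, transverse count.*

This follows from Theorem A and generic smoothness of the morphism to $\mathcal M_{g,n}\times X^n$.

**Theorem B.** *For positive integers $r,\lambda$ there is $e=e(r,\lambda)$ with the following property. Embed $X$ in a projective space, and consider a dominant component of maps of degree at most $\lambda g$. Either it is unobstructed, or its general member lies in a hypersurface of degree $e$ not containing $X$.*

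**Theorem C.** *Let $X\subset\mathbb P^{r+1}$ be a smooth quadric with $r\ge3$, and let $\Delta=\emptyset$. If $g$ is large in terms of $r$, every dominant component whose general member lies in no hyperplane is unobstructed.*

Now let $X$ be toric, with torus $T$, cocharacter lattice $\mathsf N$ and character lattice $\mathsf M$. When $\Delta$ is the toric boundary, the contact orders amount to nonzero *contact vectors* $v_1,\dots,v_m\in\mathsf N$ with sum zero. They are defined by $\operatorname{div}f^*\tau=\sum_j\langle\tau,v_j\rangle q_j$ for $\tau\in\mathsf M$.

**Theorem D.** *Let $X$ be a smooth projective toric variety.*

1. *Consider either ordinary maps, or logarithmic maps with contact vectors in a fixed finite set $\Sigma$. There is one projective embedding of $X$ such that, in every genus and class, every dominant component whose general member lies in no hyperplane is unobstructed.*
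2. *Let the contact vectors take $l$ distinct values, and let $n\ge3$. If $g>0$, assume that $n\ge n_0(r)$ and $n>2r\binom lr$. For general $(C,p_i)$ and $x_i$, a logarithmic map with $f(p_i)=x_i$ exists if and only if*
$$\#\{j:v_j\notin W\}\ \ge\ (n+g-1)\operatorname{codim}W\quad\text{for every subspace }W\subset\mathsf N_{\mathbb Q}. \tag{2}$$

Part 1 answers the question of Cela and Lian, though less explicitly than their classification for surfaces. Part 2 extends the vanishing criterion of [LS] from projective bundles in genus $0$ to all toric varieties and all genera.

### Method

An obstruction that persists in a family produces a matrix of differentials on $C$ whose rank at each point is at most $2r$. If the curves pass through many points, the polar parts of this matrix have large rank. These two properties are incompatible when $C$, viewed as a hyperbolic surface, has no short closed geodesic (§§3–4). It follows that obstructed curves lie in subvarieties with small normal bundle (§5). Such subvarieties cannot pass through $r+2$ general points (§6).

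We use the following theorem of Liu–Petri [LiP] and Katz–Sabourau [KS], which builds on Buser–Sarnak [BS].

**Systole theorem.** *For all large $g$ there is a closed hyperbolic surface of genus $g$ whose systole (the length of a shortest closed geodesic) exceeds $\frac1{10}\log g$.*

Call such curves *thick*. Thickness is open in the classical topology. So in an irreducible family with one thick member, the thick members are Zariski dense.

## 2. Families

A *family in $X$* consists of a smooth irreducible variety $B$, a smooth projective family $\pi:\mathcal C\to B$ of genus $g$ curves, and a morphism $F:\mathcal C\to X$ that is nonconstant on fibres. We shrink $B$ freely, and write $f:C\to X$ for the member over $b\in B$.

The family *sweeps out* $Y=\overline{F(\mathcal C)}$. It *passes through $n$ general points of $Y$* if the fibre power $\mathcal C^n$ dominates $Y^n$. The Kodaira–Spencer map $\kappa:T_bB\to H^1(T_C)$ is the coboundary of
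$$0\to T_C\to T_{\mathcal C}|_C\to T_bB\otimes\mathcal O_C\to0 .$$
The family has *general moduli* if $\kappa$ is surjective. Put
$$\mathcal T_B=\operatorname{im}\bigl(dF:T_{\mathcal C}|_C\to f^*T_X\bigr),\qquad U_B=\operatorname{im}\bigl(H^0(T_{\mathcal C}|_C)\to H^0(\mathcal T_B)\bigr).$$
For general $b$, the generic fibre of $\mathcal T_B$ is that of $f^*T_Y$.

The family is *full* if each member is given a vector bundle $E\supset\mathcal T_B$, with the same generic fibre as $f^*T_X$, such that
$$\dim U_B\ge\chi(E).$$

Given a dominant component, take $B$ étale over its reduction. This family has general moduli. For $g\ge2$ it is full with $E=E_f$, for the following reasons.

Vector fields tangent to the sections $q_j$ map to logarithmic vector fields. Every vector field is locally the sum of such a field and a vertical one, so $\mathcal T_B\subset E_f$. In the same way, first-order deformations with $C$ fixed inject into $H^0(E_f)$.

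With the $q_j$ also fixed, the tangent and obstruction spaces are $H^0$ and $H^1$ of $f^*T_X(-\log\Delta)$. This subsheaf has colength $m$ in $E_f$, and the $q_j$ contribute $m$ parameters. So the standard dimension estimate shows that the fibres of $B\to M_g$ have dimension at least $\chi(E_f)$. Hence $\dim U_B\ge\chi(E_f)$.

We prove Theorems A and B for all full families with general moduli, with conclusion $H^1(E)=0$. Fullness is used only in large genus.

## 3. Two estimates

The first proof uses operator scaling, in the spirit of [Gu, DGOS].

**Lemma 1.** *Let $\Lambda$ be a finite-dimensional space of bounded measurable functions on a probability space, with $\sup|\alpha|\le M\int|\alpha|$ for all $\alpha\in\Lambda$. Let $A$ be a matrix with entries in $\Lambda$ such that $\operatorname{rk}A(x)\le k$ for all $x$. Then $\operatorname{rk}\ell(A)\le kM$ for every linear functional $\ell$ on $\Lambda$.*

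*Proof.* Let $N=\operatorname{rk}\ell(A)>0$. Consider the $N\times N$ matrices over $\Lambda$ with pointwise rank at most $k$ and $|\det\ell(\cdot)|=1$. They form a closed set, which contains a multiple of a submatrix of $A$. Replace $A$ by an element of this set that minimizes the norm $\int\|A(x)\|_1$, where $\|\cdot\|_1$ is the trace norm. Let $\nu>0$ be the minimum.

Write $A=|A^*|^{1/2}U|A|^{1/2}$ pointwise, with $U$ unitary. Put $P_1=\int|A^*|$ and $P_2=\int|A|$. Both have trace $\nu$. By Cauchy–Schwarz, for all vectors $s,t$,
$$\int|t^*As|\le(t^*P_1t)^{1/2}(s^*P_2s)^{1/2}. \tag{3}$$
Since $\ell(A)$ is invertible, this shows that $P_1$ and $P_2$ are positive definite.

The trace norm of a product is at most the product of the Hilbert–Schmidt norms. Therefore
$$\int\|P_1^{-1/2}AP_2^{-1/2}\|_1\le\Bigl(\int\operatorname{tr}(P_1^{-1}|A^*|)\Bigr)^{1/2}\Bigl(\int\operatorname{tr}(P_2^{-1}|A|)\Bigr)^{1/2}=N .$$
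The matrix $(\det P_1P_2)^{1/(2N)}P_1^{-1/2}AP_2^{-1/2}$ lies in our set. Minimality and the inequality of arithmetic and geometric means give
$$\nu\le N(\det P_1P_2)^{1/(2N)}\le\nu .$$
Equality forces $P_1=P_2=(\nu/N)I$.

Now (3) and the hypothesis on $\Lambda$ bound the operator norm of each $A(x)$ by $M\nu/N$. Hence $\|A(x)\|_1\le kM\nu/N$. Integrating gives $N\le kM$. ∎

**Lemma 2.** *There are absolute constants $\sigma,R_0,C_1$ with the following property. Let $C$ be a closed hyperbolic surface of systole greater than $2R$, where $R\ge R_0$. Let $D\subset C$ have pairwise distances at least $\sigma$, and put $G=\{x:\operatorname{dist}(x,D)\ge1\}$. If $\alpha\in H^0(K_C(2D))$ has no residues, then*
$$\sup_G|\alpha|\le C_1R^{-1/2}\int_G|\alpha|\,dA .$$

*Proof.* Take $\sigma\ge10$ and $R_0\ge\max(\sigma,100)$. Implied constants are absolute and independent of $\sigma$.

Fix $o\in G$ and lift everything to the unit disc, with $o$ at the origin. The lifted set $D$ is still $\sigma$-separated, and $\alpha=dh$, where $h$ is meromorphic with at most simple poles on $D$. The ball $B(o,R)$ embeds in $C$. So it suffices to show that $|dh(o)|\lesssim R^{-1/2}I$, where $I=\int_{G\cap B(o,R)}|dh|\,dA$.

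*Step 1: remove the poles.* For $a\in D$, let $I_a$ be the integral of $|dh|$ over the annulus $1\le\operatorname{dist}(\cdot,a)\le4$. These annuli are disjoint and lie in $G$. By the mean value inequality, there is a constant $c_a$ with $|dh|+|h-c_a|\lesssim I_a$ where $2\le\operatorname{dist}(\cdot,a)\le3$. Apply the maximum principle to $z(h-c_a)$, with $z$ a disc coordinate centred at $a$. This gives $\int_{B(a,3)}|h-c_a|\,dA\lesssim I_a$.

Using a fixed radial cutoff, define a smooth function $u$ equal to $c_a$ on $B(a,2)$ and to $h$ outside the balls $B(a,3)$. Then
$$\int_{B(o,R-7)}(|du|+|h-u|)\,dA\lesssim I. \tag{4}$$

*Step 2: find a circle on which $h$ is small.* Use polar coordinates $(t,\phi)$, so that $dA=\sinh t\,dt\,d\phi$. By (4), there is a circle of radius $t_0\in[R/2,R-7]$ along which $\int|du|\,ds\lesssim I/R$. Subtracting a constant from $h$ and $u$, we may assume that $|u|\lesssim I/R$ on this circle. Integrating along radii gives, for $1\le\rho\le t_0$,
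$$\int_0^{2\pi}|u(\rho,\phi)|\,d\phi\lesssim \frac IR+\frac I{\sinh\rho}.$$
By (4) again, we can choose $\rho\in[\log R,\log R+1]$ so that the circle of radius $\rho$ misses $D$ and $\int|h-u|(\rho,\phi)\,d\phi\lesssim I/R$. Then $\int|h(\rho,\phi)|\,d\phi\lesssim I/R$.

*Step 3: return to the origin.* Let $\mathsf b$ be the Blaschke product with zeros $D\cap B(o,\rho)$. Since $|\mathsf b|\le1$, Cauchy's formula gives $|\mathsf bh|\lesssim I/R$ on $B(o,\frac12)$. Let the zeros $a$ have coordinates $(t_a,\phi_a)$. Since $t_a\ge1$, for $y\in B(o,\frac12)$ we have
$$-\log|\mathsf b(y)|=-\sum_a\log\tanh\frac{\operatorname{dist}(y,a)}2\lesssim\sum_ae^{-t_a}.$$

The boxes $t_a\le t\le t_a+\sigma/4$, $|\phi-\phi_a|\le e^{-t_a}$ lie in the disjoint balls $B(a,\sigma/2)$. Adding their $dt\,d\phi$-measures gives
$$\frac\sigma2\sum_ae^{-t_a}\le2\pi\Bigl(\rho+\frac\sigma4\Bigr).$$
Thus $-\log|\mathsf b|\le C'(1+\rho/\sigma)$ on $B(o,\frac12)$, with $C'$ absolute. Fix $\sigma=\max(10,2C')$. Then $|h|\lesssim IR^{-1/2}$ on $B(o,\frac12)$, and Cauchy's estimate finishes the proof. ∎

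## 4. Vanishing for families through many points

The next result improves the threshold $n>g$ to $n=o(g)$. It does not require fullness.

**Proposition 3.** *There is an absolute constant $C_0$ with the following property. Let a family over $Z$ sweep out a variety $Y$ of dimension $k$ and pass through $n$ general points of $Y$. Suppose that $\kappa$ has corank at most $d$. Assume either that $n>g$, or that $g\ge2$, some member is thick, and*
$$n>C_0\Bigl(\frac{kg}{\sqrt{\log g}}+d\Bigr).$$
*Then $h^1(\mathcal T_Z)\le d$ for general $b\in Z$.*

*Proof.* Suppose that $h^1(\mathcal T_Z)>d$ for general $b$.

*Step 1: a family of holomorphic forms.* We begin as Arbarello and Cornalba do [AC]. An element of $H^1(\mathcal T_Z)^*=\operatorname{Hom}(\mathcal T_Z,K_C)$ restricts to an element of $\operatorname{Hom}(T_C,K_C)=H^1(T_C)^*$ that annihilates $\operatorname{im}\kappa$. So some nonzero homomorphism $\mathcal T_Z\to K_C$ kills $T_C$.

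By generic flatness and base change, we may shrink $Z$ and choose these homomorphisms in a family. Composing with $dF$ gives
$$\theta:T_{\mathcal C}\to K_{\mathcal C/Z},\qquad\theta(T_{\mathcal C/Z})=0 .$$
On a dense open subset of $\mathcal C$ we can write
$$\theta=\sum_{i=1}^kdx_i\otimes\omega_i .$$
Here the $x_i$ are pulled back from a transcendence basis of $\mathbb C(Y)$, and the $\omega_i$ are rational relative $1$-forms.

Fix a general $b$, and put $V=T_bZ$. Then $\theta$ induces a linear map $\theta:V\to H^0(K_C)$. The differential of $\mathcal C^n\to Y^n$ is generically surjective. Hence $V\to\bigoplus_iK_C|_{p_i}$ is surjective for general $p_1,\dots,p_n$, and
$$n\le\dim\theta(V)\le g. \tag{5}$$
This settles the case $n>g$. In the other case we choose $b$ so that $C$ is thick. By taking $C_0$ large, we may also assume that $g$ exceeds any given absolute constant.

*Step 2: a pairing with values in differentials without residues.* Use local holomorphic coordinates $(z,t)$ on $\mathcal C$, where $t$ are coordinates on $Z$. A prime denotes $\partial_z$. For $v\in V$, let $\partial_v$ be the corresponding constant vector field.

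Write $\omega_i=y_i\,dz$ and $\theta(\partial_v)=\theta_v\,dz$. The function $\theta_v(z,t)$ is holomorphic, and
$$\sum y_ix_i'=0,\qquad\theta_v=\sum y_i\,\partial_vx_i,\qquad\theta_v'=\sum\bigl(y_i'\,\partial_vx_i-x_i'\,\partial_vy_i\bigr). \tag{6}$$
The third identity follows by differentiating the first two.

A *lift* of $v$ is a meromorphic section $\tilde v$ of $T_{\mathcal C}|_C$ projecting to $v$. Locally $\tilde v=\partial_v+\xi(z)\partial_z$. A lift acts on functions and relative forms by the Lie derivative along any projectable extension:
$$\tilde v\cdot x=\partial_vx+\xi x',\qquad\tilde v\cdot(y\,dz)=\bigl(\partial_vy+(\xi y)'\bigr)dz .$$
For lifts $\tilde v$ and $\tilde w=\partial_w+\eta\,\partial_z$, define a meromorphic $1$-form on $C$ by
$$\Omega(\tilde v,\tilde w)=\sum_{i=1}^k\bigl[(\tilde w\cdot x_i)(\tilde v\cdot\omega_i)-(\tilde v\cdot x_i)(\tilde w\cdot\omega_i)\bigr]. \tag{7}$$
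Expand this using (6). The terms in $\xi\eta$ cancel, and those in $\xi'\eta$ and $\xi\eta'$ vanish. What remains is
$$\Omega(\tilde v,\tilde w)=(\partial_v\theta_w-\partial_w\theta_v)\,dz+d(\xi\theta_w-\eta\theta_v). \tag{8}$$
So $\Omega(\tilde v,\tilde w)$ has no residues, and it has poles only where $\tilde v$ or $\tilde w$ does.

*Step 3: choice of poles.* A maximal $(\sigma+2)$-separated subset of $C$ has at least $2c_1g$ points, for an absolute $c_1\in(0,1)$, because $C$ has area $4\pi(g-1)$. Put $N=\lfloor c_1n\rfloor$. Choose discs $O_1,\dots,O_N,O_1',\dots,O_N'$ at pairwise distance at least $\sigma$.

For $a\in C$ with local coordinate $z$, let $\mathsf s(a)\in H^1(T_C)$ be the Schiffer class, that is, the coboundary of the principal part $z^{-1}\partial_z$. It is dual to evaluation of quadratic differentials at $a$. So the classes $\mathsf s(a)$, for $a$ in any disc, span $H^1(T_C)$.

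Extend $\kappa$ to a surjection from $\hat V=V\oplus\mathbb C^d$, and extend $\theta$ by zero. For any disc, the vectors $w$ with $\kappa(w)\in\mathbb C\,\mathsf s(a)$ for some $a$ in that disc span $\hat V$. By (5), we can therefore choose successively:

- points $a_j'\in O_j'$ and vectors $w_j\in\hat V$, with $\kappa(w_j)\in\mathbb C\,\mathsf s(a_j')$ and $\theta(w_1),\dots,\theta(w_N)$ linearly independent;
- points $a_i\in O_i$ such that the matrix $\bigl(\theta(w_j)(a_i)\bigr)$ is invertible;
- vectors $v_i\in\hat V$ with $\kappa(v_i)=\mathsf s(a_i)$.

Let $L,L'\subset\mathbb C^N$ be the spaces of vectors $\zeta,\zeta'$ for which $v=\sum\zeta_iv_i$ and $w=\sum\zeta_j'w_j$, respectively, lie in $V$. Both have codimension at most $d$.

By the definition of $\kappa$, such a $v$ has a lift $\tilde v$ with principal part $\pm\zeta_iz^{-1}\partial_z$ at $a_i$ and no other poles. The sign is a fixed convention. The lift is unique since $H^0(T_C)=0$, so it depends linearly on $\zeta$. Likewise $w$ has a lift $\tilde w$, linear in $\zeta'$, with at most simple poles at the $a_j'$.

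*Step 4: comparison of ranks.* Let $D$ consist of the $a_i$ and the $a_j'$, and let $\Lambda\subset H^0(K_C(2D))$ be the space of forms without residues. By (8), $\Omega$ defines a bilinear map $L\times L'\to\Lambda$. By (7), its value at a general point of $C$ has rank at most $2k$. By continuity, the same holds at every point outside $D$.

Let $\ell(\alpha)$ be the sum of the coefficients of $z^{-2}dz$ in $\alpha$ at $a_1,\dots,a_N$. By (8),
$$\ell\bigl(\Omega(\tilde v,\tilde w)\bigr)=\mp\sum_{i,j}\zeta_i\zeta_j'\,\theta(w_j)(a_i).$$
This form has rank at least $N-2d$ on $L\times L'$.

Apply Lemma 2 with $R=\frac1{20}\log g$. Give $G$ its normalized area measure, and trivialize $K_C$ by a measurable unit frame. Then Lemma 1 applies to $\Lambda$ with $M=4\pi gC_1R^{-1/2}$, and gives
$$\lfloor c_1n\rfloor-2d\le8\pi C_1\,kg\,R^{-1/2}.$$
For $C_0$ large this contradicts the hypothesis on $n$. ∎

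## 5. The structure of an obstructed family

Write $\mu_{\min}$ for the least slope of a nonzero quotient bundle.

**Proposition 4.** *Let $0<\varepsilon<1$, and let $g$ be large in terms of $r$ and $\varepsilon$. Consider a full family with general moduli over $B$. Either $H^1(E)=0$ for general $b$, or there are smooth dominant morphisms $B\leftarrow B'\to S$ of smooth irreducible varieties with the following property.*

*For a Zariski dense set of $s\in S$, the fibre $Z=B'_s$ is irreducible and sweeps out a subvariety $Y\subset X$ of codimension $c\ge1$. For general $b\in Z$, the bundles $\mathcal T_Z$ and $Q=(E/\mathcal T_Z)/\mathrm{torsion}$ satisfy*
$$\mu_{\min}(\mathcal T_Z)\ge(1-\varepsilon)g,\qquad\deg Q\le(c+\varepsilon)g. \tag{9}$$

*Proof.* Let $e_j$ be the dimension of the image of $\mathcal C^j\to X^j$, and put $k_j=e_{j+1}-e_j$. This is the transcendence degree of $F(p_{j+1})$ over the field generated by $F(p_1),\dots,F(p_j)$. By symmetry in the points,
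$$r\ge k_0\ge k_1\ge\dots\ge1 .$$

Put $\gamma=g/\sqrt{\log g}$, and define
$$j_0=0,\qquad j_{t+1}=j_t+\lfloor C_0r(\gamma+j_t)\rfloor+1 .$$
Then $j_t+\gamma\le(C_0r+2)^t\gamma$. Let $t$ be minimal with $k_{j_t}=k_{j_{t+1}}$, so that $t<r$. Put $j=j_t$ and $n=j_{t+1}-j_t$.

Take $B'=\mathcal C^j$ and pull the family back to it. Let $S$ be a model of the algebraic closure in $\mathbb C(B')$ of the field generated by $F(p_1),\dots,F(p_j)$. After shrinking, $B'\to S$ is smooth with irreducible fibres. For large $g$,
$$d:=\dim S\le rj\le r(C_0r+2)^r\gamma\le\varepsilon g/2 .$$

A general fibre $Z$ sweeps out a variety $Y$ of dimension $k_j$. It passes through $n$ general points of $Y$, because $e_{j+n}-e_j=nk_j$. Its Kodaira–Spencer map has corank at most $d$. Since $B'$ dominates $M_g$, the systole theorem shows that $Z$ has a thick member for a Zariski dense set of $s$. For such $s$, Proposition 3 gives $h^1(\mathcal T_Z)\le d$ for general $b\in Z$.

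If $k_j=r$, then $t=0$ by minimality. So $Z=B$ and $d=0$. Now $\mathcal T_B$ has rank $r$ and $H^1(\mathcal T_B)=0$, which gives $H^1(E)=0$.

Otherwise $c=r-k_j\ge1$. Every quotient bundle of $\mathcal T_Z$ has $h^1\le d$. By Riemann–Roch, $\mu_{\min}(\mathcal T_Z)\ge g-1-d$.

Smooth base change does not change $U_B$, and $U_Z$ has codimension at most $d$ in $U_{B'}$. So fullness gives $h^0(\mathcal T_Z)\ge\chi(E)-d$. Therefore
$$\chi(Q)\le\chi(E)-\chi(\mathcal T_Z)\le2d,$$
that is, $\deg Q\le c(g-1)+2d$. This proves (9). ∎

Because $s$ ranges over a dense set, $Z$ can be chosen to meet any prescribed dense open subset of $B'$.

We record one consequence of (9). Let $Y\dashrightarrow Y'$ be a dominant rational map to a smooth projective variety of positive dimension. The induced map $\mathcal C_Z\dashrightarrow Y'$ is defined outside codimension two, hence along a general fibre $C$. Call its restriction $f':C\to Y'$. Its differential induces a generically surjective homomorphism $\mathcal T_Z\to f'^*T_{Y'}$. Therefore
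$$\mu_{\min}(f'^*T_{Y'})\ge(1-\varepsilon)g. \tag{10}$$

## 6. Proofs of Theorems A, B and C

Let $\alpha_{k,c}(s)$ be the least degree of a nonzero polynomial on $\mathbb C^k$ with multiplicity at least $c$ at $s$ general points. Clearly $\alpha_{k,c}(s)\ge c$ for $s\ge1$.

For $s>k$ we have $\alpha_{k,c}(s)\ge c+1$. Otherwise, some derivative of order $c-1$ would be a nonzero affine function vanishing at $k+1$ general points. Hence
$$\sum_{s=1}^{n-1}\alpha_{k,c}(s)\ge c(n-1)+(n-1-k). \tag{11}$$

The next lemma applies the standard method of bounding jets along a curve (see [Bo]) to an interpolation determinant.

**Lemma 5.** *Let $\mathcal Q$ be a bundle of rank $c$ on a smooth variety $Y$ of dimension $k\ge1$. Suppose that $W\subset H^0(\mathcal Q)$ maps isomorphically to $\bigoplus_{i=1}^n\mathcal Q|_{y_i}$ for general $y_i$. If $f:C\to Y$ has $\mu_{\min}(f^*T_Y)\ge\mu\ge0$, then*
$$n\deg f^*\mathcal Q\ \ge\ \mu\sum_{s=1}^{n-1}\alpha_{k,c}(s).$$

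*Proof.* The determinant of the evaluation map is a nonzero section $\delta$ of $(\det\mathcal Q)^{\boxtimes n}$ on $Y^n$. Subtracting rows in a local trivialization shows that $\delta$ vanishes to order at least $c$ along each diagonal $y_i=y_j$.

Let $a$ be the least multiplicity of $\delta$ at a point of the curve $(f,\dots,f)(C)$. The degree $a$ Taylor term of $\delta$ is a nonzero section of
$$\operatorname{Sym}^a\bigl((f^*\Omega_Y)^{\oplus n}\bigr)\otimes(\det f^*\mathcal Q)^{\otimes n}.$$
In characteristic zero, tensor products of semistable bundles are semistable. So this bundle has maximal slope at most $n\deg f^*\mathcal Q-a\mu$, and this number must be nonnegative.

At a point of multiplicity $a$, the Taylor term is a nonzero polynomial $P$ of degree $a$ on $(\mathbb C^k)^n$ that vanishes to order at least $c$ along every diagonal. We claim that any such polynomial has degree at least $\sum_{s<n}\alpha_{k,c}(s)$.

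Write $P=\sum_IP_I(y_1,\dots,y_{n-1})\,y_n^I$. Fixing general $y_1,\dots,y_{n-1}$ shows that $P_I\ne0$ for some $I$ with $|I|\ge\alpha_{k,c}(n-1)$. This $P_I$ vanishes to order at least $c$ along the remaining diagonals. The claim follows by induction on $n$. ∎

### Proof of Theorem A

If $n>g$, apply Proposition 3 with $Z=B$ and $d=0$. This covers the case $g<g_0\le n$. It remains to treat $n=r+2$ with $g$ large.

Apply Proposition 4 with $\varepsilon=(r+2)^{-2}$, and suppose that its second alternative holds. Shrink $B'$ so that, for every member $C$, the differential of $\mathcal C_{B'}^n\to X^n$ is surjective at a general point of $C^n$.

The varieties $Y$ are the general fibres of the closure of the image of $\mathcal C_{B'}$ in $S\times X$. Their variation gives a linear map $\nu$ from $T_sS$ to the rational sections of the normal bundle $N_{Y/X}$. For general $b\in Z$, the composite
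$$T_{\mathcal C_{B'}}|_C\to E\to Q$$
kills $T_{\mathcal C_Z}|_C$. It therefore induces a homomorphism $T_sS\otimes\mathcal O_C\to Q$. At the generic point of $C$ this is $f^*\nu$.

By our choice of $B'$, the space $T_sS$ surjects onto $\bigoplus_{i=1}^nQ|_{p_i}$ for general $p_i$. So some subspace $W\subset T_sS$ of dimension $cn$ maps isomorphically to $\bigoplus_iN_{Y/X}|_{y_i}$ for general $y_i\in Y$.

The generic surjection $W\otimes\mathcal O\to N_{Y/X}$ defines a rational map from $Y$ to a Grassmannian. Resolve it on a smooth projective model $Y'$, and let $\mathcal Q$ be the pullback of the universal quotient. For general $b\in Z$, the bundle $f'^*\mathcal Q$ is the image of $W\otimes\mathcal O_C\to Q$, since both are locally free quotients of $W\otimes\mathcal O_C$ and they agree generically. Hence $\deg f'^*\mathcal Q\le\deg Q$.

Put $k=\dim Y$, so that $n=k+c+2$. The right side of (11) is then $cn+1$. Lemma 5, (9) and (10) give
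$$n(c+\varepsilon)\ge(1-\varepsilon)(cn+1).$$
This says that $\varepsilon\,(n(c+1)+1)\ge1$. But $n(c+1)+1\le r(r+2)+1<(r+2)^2$, a contradiction. ∎

### Proof of Theorem B

If $r=1$, the curves pass through any number of general points, and Proposition 3 applies. Let $r\ge2$. Let $g_1$ be the threshold in Proposition 4 for $\varepsilon=\frac12$.

The Hilbert function of $X$ in degree $e$ is at least $\binom{e+r}r$. Choose $e$ so that
$$\binom{e+r}r>\max\bigl(e\lambda g_1+1,\ 2(4e\lambda+1)^{r-1}\bigr).$$
If $g<g_1$, then $h^0(f^*\mathcal O(e))\le e\lambda g_1+1$, so the required hypersurface exists.

Let $g\ge g_1$, and suppose that the second alternative of Proposition 4 holds. Let $k=\dim Y$, and let $n$ be the Hilbert function of $Y$ in degree $e$. Put $a=4e\lambda+1$.

Suppose that $n\ge2a^k$. Since $\alpha_{k,1}(s)\ge a$ for $s\ge a^k$, we have $\sum_{s<n}\alpha_{k,1}(s)\ge an/2$. Apply Lemma 5 and (10) to $\mathcal O(e)$ on a resolution of $Y$. This gives $ne\lambda g\ge ang/4$, which is false.

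So $n<2a^{r-1}$, and $Y$ lies in a hypersurface of degree $e$ not containing $X$. Thus a dense set of members lies in such hypersurfaces. This condition is closed, so it holds for the general member. ∎

### Proof of Theorem C

Suppose that the second alternative of Proposition 4 holds, with $\varepsilon$ small in terms of $r$. We may assume that $Y$ lies in no hyperplane. Put $k=\dim Y$ and $\mu=(1-\varepsilon)g$.

Let $\varphi:Y\dashrightarrow\mathbb P^{n-1}$ have a nondegenerate image of dimension $a$. Applying Lemma 5, (10) and (11) to a resolution of the image gives
$$\deg(\varphi\circ f)\ge\mu\,\frac{2n-2-a}n. \tag{12}$$
For the inclusion of $Y$, this says $\deg f\ge\mu\bigl(1+\frac c{r+2}\bigr)$.

Now let $\varphi$ be the Gauss map in Plücker coordinates. It sends $y$ to the affine tangent space $\hat T_y\subset\mathbb C^{r+2}$, of dimension $k+1$. Let the closure $\Gamma$ of its image have dimension $a$ and span $\Pi\cong\mathbb P^{n-1}$.

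By the Euler sequence, the saturation of $\mathcal T_Z$ in $f^*T_X$ has degree $(k+1)\deg f-\deg(\varphi\circ f)$. Since $\deg f^*T_X=r\deg f$,
$$\deg Q=(c-1)\deg f+\deg(\varphi\circ f)\ge\mu\Bigl(c+\frac{c(c-1)}{r+2}+\frac{n-2-a}n\Bigr).$$
For fixed $r$ there are finitely many possible triples $(c,n,a)$. So for small $\varepsilon$, (9) forces either $n=a+1$, or $n=a+2$ and $c=1$.

Note that $\hat T_y\subset y^\perp$ for the quadratic form defining $X$. If all the $\hat T_y$ contained a common nonzero vector $w$, then $Y$ would lie in $w^\perp$. So they have no such common vector.

Suppose that $\Pi$ lies in the Grassmannian. By the description of linear subspaces of a Grassmannian, the $\hat T_y$ either share a $k$-dimensional subspace or lie in one subspace of dimension $k+2\le r+1$. Both are impossible.

Hence $c=1$, and $\Gamma$ is a hypersurface of degree at least two in $\Pi$. Identify each $\hat T_y$ with its annihilator, a decomposable $2$-form. Choose $\eta\in\Pi$ indecomposable. The line joining $\eta$ to a general point of $\Gamma$ meets $\Gamma$ again. So $\eta$ has rank four, and the annihilators all lie in its four-dimensional support. The $\hat T_y$ then share a subspace of dimension $r-2\ge1$, a contradiction. ∎

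## 7. Toric varieties

For a map meeting $T$, identify the generic fibre of $E=E_f$ with $\mathsf N\otimes\mathbb C(C)$. In the logarithmic case, $E$ consists of the sections of $\mathsf N\otimes\mathcal O(\sum q_j)$ whose residue at $q_j$ lies in $\mathbb Cv_j$.

### Proof of Theorem D(1)

For ordinary maps, let $\Sigma$ be the set of primitive ray generators, and let $D_v$ be the pullback of the boundary divisor corresponding to $v$. For logarithmic maps, let $D_v=\sum_{v_j=v}q_j$. In both cases
$$v\otimes\mathcal O(D_v)\subset E,\qquad\operatorname{div}f^*\tau=\sum_{v\in\Sigma}\langle\tau,v\rangle D_v .$$

Let $W\subset\mathsf N_{\mathbb Q}$ be spanned by those $v$ with $\deg D_v>2g-2$. Let $E''\subset E$ be the subbundle with generic fibre $W\otimes\mathbb C(C)$. It contains a direct sum of nonspecial line bundles of the same rank, so $H^1(E'')=0$. If $W=\mathsf N_{\mathbb Q}$ we are done. Otherwise put $E'=E/E''$, so that $H^1(E)=H^1(E')$.

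For each of the finitely many possible $W$, fix a basis $\tau_1,\dots,\tau_{r'}$ of $W^\perp\cap\mathsf M$. Consider
$$f'=[1:f^*\tau_1:\dots:f^*\tau_{r'}]:C\to\mathbb P^{r'}.$$
Only divisors $D_v$ of degree at most $2g-2$ contribute poles. So $\deg f'\le\lambda g$, with $\lambda$ depending only on $\Sigma$ and the chosen bases. If $g\le1$, then $f'$ is constant.

If $f'$ is nonconstant, the maps $f'$ form a family with general moduli in $\mathbb P^{r'}$. It is full with respect to $E'$, because the image of $U_B$ in $H^0(E')$ has dimension at least $\chi(E)-h^0(E'')=\chi(E')$.

By Theorem B for full families, either $H^1(E')=0$, or the monomials in the $\tau_i$ of degree at most $e(r',\lambda)$ become linearly dependent on $C$. The latter also holds when $f'$ is constant.

Embed $X$ by a complete very ample linear system whose polytope contains a translate of each of these finitely many sets of monomials. A curve lying in no hyperplane meets $T$, and each of these sets is linearly independent on it. ∎

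### Proof of Theorem D(2)

Put $P=p_1+\dots+p_n$ and $K=n+g-1=h^0(K_C(P))$. Serre duality identifies $H^1(E(-P))^*$ with the kernel of
$$\mathsf M\otimes H^0(K_C(P))\longrightarrow\bigoplus_jK_C|_{q_j},\qquad\omega\mapsto\bigl(\langle\omega,v_j\rangle(q_j)\bigr)_j. \tag{13}$$

*Necessity.* Take a general point of a component dominating $\mathcal M_{g,n}\times X^n$. Then $H^1(E)=0$. For $g>0$ this is Theorem A, and for $g=0$ it holds because $E\supset\mathsf N\otimes\mathcal O$.

By generic smoothness, $H^0(E)\to E|_P$ is surjective. So $H^1(E(-P))=0$, and (13) is injective. On $W^\perp\otimes H^0(K_C(P))$, only the coordinates with $v_j\notin W$ can be nonzero. This gives (2).

*Sufficiency.* Edmonds's theorem [Ed] states that a matroid of rank $r$ has $K$ disjoint bases if and only if the complement of every subset $A$ has at least $K(r-\operatorname{rk}A)$ elements. So (2) gives a partition
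$$\{1,\dots,m\}=J_0\sqcup J_1\sqcup\dots\sqcup J_K$$
in which $(v_j)_{j\in J_i}$ is a basis of $\mathsf N_{\mathbb Q}$ for each $i\ge1$. Order the bases so that equal ones are consecutive.

For $i\ge1$, define numbers $c_j$, $j\in J_i$, by
$$u_i:=\sum_{j\in J_0\cup\dots\cup J_{i-1}}v_j=\sum_{j\in J_i}c_jv_j .$$
Call $i$ *good* if no $c_j$ with $j\in J_i$ equals $0$ or $-1$. Along a run of equal bases, each coefficient increases by one at each step. So each run contains at most $2r$ indices that are not good. There are at most $\binom lr$ runs, so we can choose a set $I$ of $g$ good indices.

Following Eisenbud and Harris [EH], we work on a cuspidal rational curve. For large $t$, put $z_i=t^i$, and put $q_j=t^iy_j$ for $j\in J_i$. Let $C_*$ be $\mathbb P^1$ with ordinary cusps at the $z_i$ with $i\in I$. Mark $\infty$ and the other $n-1$ points among $z_1,\dots,z_K$. For $j\in J_i$ with $i\notin I$, fix distinct numbers $y_j\ne0,1$.

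The map $f=\prod_j(z-q_j)^{v_j}$ descends to $C_*$ exactly when
$$\sum_j\frac{z_i}{z_i-q_j}\,v_j=0\qquad(i\in I).$$
These equations are holomorphic in $1/t$. At $1/t=0$ they read $u_i+\sum_{j\in J_i}v_j/(1-y_j)=0$. This system has the nondegenerate solution $y_j=1+1/c_j\ne0,1$. By the implicit function theorem, the solution persists for large $t$. Two of the $q_j$ can coincide only if their indices belong to the same $J_i$ with $i\in I$.

Next we check that (13) is injective on $C_*$, where $K_{C_*}$ is the dualizing sheaf. A basis of $H^0(K_{C_*}(P))$ consists of the forms $\phi_i\,dz/z$, where
$$\phi_i=\frac{z_iz}{(z-z_i)^2}\quad(i\in I),\qquad\phi_i=\frac z{z-z_i}\quad(i\notin I).$$
For $j\in J_{i'}$, the value $\phi_i(q_j)$ has a finite limit as $t\to\infty$. The limit is zero if $i'<i$ and nonzero if $i'=i$. So the square submatrix of (13) indexed by $J_1\cup\dots\cup J_K$ tends to an invertible block triangular matrix. Fix $t$ so large that it is invertible.

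Take an algebraic versal deformation of $(C_*,P)$. Its base $S$ is smooth, and its general member is a general smooth pointed curve. Let $\mathcal J\to S$ be the smooth group space of degree zero line bundles trivialized along $P$. Its fibres have cotangent space $H^0(K_C(P))$.

On $m$-tuples of smooth unmarked points, consider the Abel–Jacobi morphism
$$\Phi(q)=\sum_jv_j\otimes\mathcal O(q_j)\in\mathsf N\otimes\mathcal J .$$
Its fibrewise codifferential is (13), so $\Phi$ is smooth at our point. The value $\Phi(q)$ lies in the subtorus $T^n/T$ exactly when $\sum v_jq_j$ is the divisor of a map $f$. In that case it records $(f(p_i))_i$ up to translation.

Hence, near our point, $\Phi^{-1}(S\times T^n/T)$ is smooth over $S\times T^n/T$, of relative dimension $m-rK$. For general $(C,p_i,x_i)$ we obtain a family of solutions of dimension $m-rK$.

It remains to show that the $q_j$ are distinct in a general solution. This is clear if $g=0$. If $g>0$, merge coincident points and add their contact vectors. The sums are nonzero, since the summands belong to one basis. We obtain logarithmic maps with $m'\le m$ contact points. By the Corollary, these move in dimension $m'-rK$. So $m'=m$. ∎

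## 8. Sharpness and limitations

**The number of points.** Let $g\ge4$ be even. A general curve has two distinct pencils of degree $g/2+1$. They define a map of degree $g+2$ to a smooth hyperplane section $\mathbb P^1\times\mathbb P^1$ of the quadric threefold $X$.

This map is birational onto its image, because a general curve is not a nontrivial cover of a curve of positive genus and the pencils have minimal degree. So the images move in dimension at least $3g-3$ inside the section. Varying the section, they pass through four general points of $X$.

However, $\chi(f^*T_X)=9$, while the $10$-dimensional space $H^0(T_X)$ injects into $H^0(f^*T_X)$. Injectivity is an open condition, so a component containing this family is obstructed. Thus $r+1$ points do not suffice when $r=3$, however large the genus.

**The degree bound.** The bound in Theorem B cannot be dropped for all $X$. Take a K3 surface with rational curves of unbounded degree. A general curve covers each of them, and for $g\ge2$ every map is obstructed because $\chi(f^*T_X)<0$.

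**What is not proved.** The constant is very large: the proof gives $\log\log g_0(r)=O(r\log r)$. We do not determine the best threshold in small genus. Our conclusions concern the general member of each component, so they give expected dimension and generic smoothness, but not smoothness at every point.

## References

- [AC] E. Arbarello, M. Cornalba, *Su una congettura di Petri*, Comment. Math. Helv. 56 (1981).
- [Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).
- [BS] P. Buser, P. Sarnak, *On the period matrix of a Riemann surface of large genus*, Invent. Math. 117 (1994).
- [CI] A. Cela, A. Iribar López, *Genus 0 logarithmic and tropical fixed-domain counts for Hirzebruch surfaces*, J. Lond. Math. Soc. 109 (2024).
- [CL1] A. Cela, C. Lian, *A Brill–Noether theorem for (toric) surfaces*, arXiv:2503.18905.
- [CL2] A. Cela, C. Lian, *Interpolation for rational curves with secants*, arXiv:2607.01432.
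- [CL3] A. Cela, C. Lian, *Brill–Noether existence with secants*, arXiv:2609.26713.
- [DGOS] Z. Dvir, A. Garg, R. Oliveira, J. Solymosi, *Rank bounds for design matrices with block entries and geometric applications*, Discrete Analysis (2018).
- [Ed] J. Edmonds, *Lehman's switching game and a theorem of Tutte and Nash-Williams*, J. Res. Nat. Bur. Standards 69B (1965).
- [EH] D. Eisenbud, J. Harris, *Divisors on general curves and cuspidal rational curves*, Invent. Math. 74 (1983).
- [Fa] G. Farkas, *Higher ramification and varieties of secant divisors on the generic curve*, J. Lond. Math. Soc. 78 (2008).
- [GH] P. Griffiths, J. Harris, *On the variety of special linear systems on a general algebraic curve*, Duke Math. J. 47 (1980).
- [Gi] D. Gieseker, *Stable curves and special divisors: Petri's conjecture*, Invent. Math. 66 (1982).
- [Gu] L. Gurvits, *Classical complexity and quantum entanglement*, J. Comput. System Sci. 69 (2004).
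- [KS] M. Katz, S. Sabourau, *Logarithmic systolic growth for hyperbolic surfaces in every genus*, arXiv:2407.02041.
- [La] E. Larson, *Interpolation for restricted tangent bundles of general curves*, Algebra Number Theory 10 (2016).
- [LiP] M. Liu, B. Petri, *Random surfaces with large systoles*, arXiv:2312.11428.
- [LP] C. Lian, R. Pandharipande, *Enumerativity of virtual Tevelev degrees*, arXiv:2110.05520.
- [LS] C. Lian, N. Sakran, *Enumerating log rational curves on some toric varieties*, arXiv:2506.13975.
- [Q] *General curves on smooth quadric hypersurfaces*, arXiv:2611.23141.
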